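\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cl}{cl}
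\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Automorphisms of the Complex Numbers that Commute with Integration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the field automorphisms of $\bC$ that respect the periods of all algebraic varieties at once. If cycles have real coefficients, there are only two. We prove that if cycles have algebraic coefficients, these automorphisms act transitively outside a countable subfield. Those that fix this subfield and a sufficiently general member of a family act on its periods through exactly the algebraic monodromy group. It follows that the complex field, expanded by all period matrices with algebraic coefficients, is quasiminimal. The main step is an existence theorem for generic solutions of systems of equations in periods.
\end{abstract}

\maketitle
\tableofcontents

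\section{Introduction}

\subsection{Periods and conjugation}
Let $X$ be a complex algebraic variety and $Y\subset X$ a closed subvariety. The periods of $(X,Y)$ are the numbers $\int_\gamma\alpha$, where $\alpha\in H^n_{\mathrm{dR}}(X,Y)$ is an algebraic de Rham class and $\gamma$ is a relative homology class; see \cite{HM}.

A field automorphism $\sigma$ of $\bC$ produces a conjugate pair $(X^\sigma,Y^\sigma)$ and a conjugate class $\alpha^\sigma$. It has no evident action on cycles, since it is almost never continuous.

\begin{defn}\label{def:commute}
An automorphism $\sigma$ of $\bC$ \emph{commutes with integration} if for all $X,Y,n$ and every $\gamma\in H_n(X,Y;\Qb)$ there is a class $\gamma^\sigma\in H_n(X^\sigma,Y^\sigma;\Qb)$ such that
\[
\sigma\Big(\int_\gamma\alpha\Big)=\int_{\gamma^\sigma}\alpha^\sigma\qquad\text{for all }\alpha\in H^n_{\mathrm{dR}}(X,Y).
\]
\end{defn}

These automorphisms form a group. It contains complex conjugation, and it is not obvious that it contains any discontinuous element.

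\subsection{Galois theory of periods}
The periods of a family, viewed as functions on the base, have a well understood Galois theory. Its group is the Zariski closure $G$ of the monodromy, and the periods generate an extension of transcendence degree $\dim G$; see for example \cite[\S2]{BPT}. Andr\'e \cite{An2} has advocated a similar theory for periods as numbers.

One would like such groups to act by automorphisms of $\bC$, as classical Galois groups do. The difficulty is that periods can be used as coefficients of new varieties, whose periods must then be respected too. More generally, a variety can be specified by equations that involve its own periods. An automorphism commuting with integration has to carry solutions of every such system to solutions of the conjugate system. Constructing one therefore requires an existence theorem for transcendental equations.

\subsection{Main results}
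The following is a simplified form of our main result, Theorem \ref{thm:orbits}. ``Almost every'' refers to Lebesgue measure.

\begin{theorem}\label{thm:main}
There is a countable algebraically closed field $k\subset\bC$ such that the group $\Sigma$ of automorphisms of $\bC$ that fix $k$ pointwise and commute with integration has the following properties.
\begin{enumerate}[label=\alph*)]
\item $\Sigma$ has cardinality $2^{2^{\aleph_0}}$ and is transitive on $\bC\setminus k$. The pointwise stabilizer of any countable subset of $\bC$ has an orbit with countable complement.
\item For each $d$, almost all points of $\bC^d$ lie in one orbit. For $t$ in this orbit, the fixed field of the stabilizer of $t$ is $k(t)$.
\item Consider a family of pairs over a smooth irreducible base $S$, all defined over $\Qb$, and fix a degree $n$. For almost every $s\in S(\bC)$ the following holds. If $\Pi$ is a period matrix of the fiber at $s$, taken in a de Rham basis over $\Qb(s)$ and a rational homology basis, and $G$ is the algebraic monodromy group in the latter basis, then
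\[
\{\sigma(\Pi):\sigma\in\Sigma,\ \sigma(s)=s\}=G(\Qb)\,\Pi .
\]
\end{enumerate}
\end{theorem}

For a subfield $E\subset\bC$, let $\bC_{\mathrm{per},E}$ be the following structure. Take the field $\bC$ and, for each family over $\Qb$ as in \S\ref{sec:families}, add the relation ``$M$ is a period matrix of the fiber at $s$ in some basis of homology with coefficients in $E$''. A structure on $\bC$ is \emph{quasiminimal} if every subset of $\bC$ definable with parameters is countable or has countable complement.

\begin{theorem}\label{thm:qm}
The structure $\bC_{\mathrm{per},\Qb}$ is quasiminimal.
\end{theorem}

Thus any property of a complex number that can be expressed through polynomial equations and such periods, with arbitrary quantifiers, either holds or fails only countably often.

\begin{rem}
Non-real coefficients are necessary in both theorems. If $E\subset\bR$, then $\bR$ is definable in $\bC_{\mathrm{per},E}$, and every automorphism of this structure is continuous (Proposition \ref{prop:real}).
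\end{rem}

\begin{rem}
The field $k$ is defined in \S\ref{sec:closure}. It contains the periods of all pairs over $\Qb$, and we do not show that these can be moved. Nor does Theorem \ref{thm:qm} imply Zilber's conjecture on the exponential, which would require cycles with integer coefficients; see \S\ref{sec:log}.
\end{rem}

\subsection{Previous work}
Our starting point is the description by Bakker--Pila--Tsimerman \cite{BPT} of the field of periods of a family. The relations that periods can satisfy as functions are governed by Ayoub's theorem \cite{Ay} and by the Ax--Schanuel theorems of Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite{BCFN} and Bakker--Tsimerman \cite{BT}. Theorem \ref{thm:generic} below goes in the converse direction: it realizes the permitted relations at prescribed values of the parameters. Algebraic independence theorems for periods over $\Qb$ have recently been announced by OpenAI (see \cite{Xi} for references); we do not use them.

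Zilber conjectured that $(\bC,+,\cdot,\exp)$ is quasiminimal; see \cite{Zi}. To our knowledge this is open. It is known for complex powers \cite{GK}, and false for some entire functions \cite{Dem}. The results closest to ours concern ``blurred'' functions. Bays--Kirby \cite{BK} and Kirby \cite{Ki3} proved quasiminimality for the exponential taken modulo certain countable groups. Aslanyan--Kirby \cite{AK} solved equations in the $j$-function and its derivatives modulo a dense subgroup of $\GL_2(\bC)$.

We follow these authors in our general strategy and in using density to find solutions. The new ingredient is a Hodge-theoretic argument, valid for every geometric variation, which shows that a suitably chosen solution satisfies no unwanted algebraic relation. For the exponential this step rests on a weak form of the Zilber--Pink conjecture \cite{BK}. In our setting the unwanted solutions can be Zariski dense (\S\ref{sec:hecke}).

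\subsection{Outline of Paper}
In \S2 we attach a foliation to a system of equations in periods and recall the form of Ax--Schanuel that we need. In \S3 we define the field $k$ and a notion of independence over it. In \S4 we prove the existence of generic solutions. In \S5 we construct the automorphisms, using the excellence theorem of \cite{BHHKK}. In \S6 we discuss elliptic curves and logarithms.

\section{Framed varieties}

\subsection{Period points}\label{sec:families}
A \emph{good family} consists of a family of pairs over a smooth irreducible affine variety $S$, all over $\Qb$, a degree $n$, and sections $\alpha_1,\dots,\alpha_r$ of its relative de Rham cohomology in degree $n$, with the following properties.
\begin{enumerate}
\item The de Rham cohomology is free on the $\alpha_j$ and commutes with base change. Its Hodge and weight filtrations are filtrations by subbundles, and its Gauss--Manin connection has regular singularities. All of these are defined over $\Qb$.
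\item The singular cohomology of the fibers forms a local system $V$, whose complexification is the sheaf of flat sections. It underlies an admissible, graded-polarizable, integral variation of mixed Hodge structures.
\end{enumerate}
Every family has these properties over a dense open subset of its base \cite{De1,HM,PS}. So every complex pair, in any degree, is a fiber of a good family. There are countably many good families.

Given a local flat basis $\gamma_i$ of rational homology, put $\Pi=(\int_{\gamma_i}\alpha_j)$. This matrix converts de Rham coordinates into Betti coordinates. It satisfies $d\Pi=\Pi A$ for a matrix $A$ of algebraic $1$-forms over $\Qb$.

A \emph{system} is a finite, possibly empty, list of good families. For a system we let $S$ be the product of the bases and $V$ the direct sum of the local systems. We take $\Pi$ and $A$ block diagonal, write $\GL$ for the group of invertible block diagonal matrices, and put $P=S\times\GL$. A \emph{period point} of $P$ is a point
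\[
(s,\lambda\Pi(s)),\qquad s\in S(\bC),\quad\lambda\in\GL(\Qb).
\]
If $\sigma$ fixes $\Qb$, then conjugation by $\sigma$ takes the fiber at $s$, with its basis $\alpha_j$, to the fiber at $\sigma(s)$. Hence such a $\sigma$ commutes with integration if and only if it preserves period points.

We use the following facts about variations on a smooth irreducible complex variety.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The connected algebraic monodromy group of a variation as in (2) is normalized by the Mumford--Tate group of a very general fiber. Its image on $\gr^WV$ is semisimple, and the kernel is unipotent \cite{De2,An1}.
\item\label{H2} A polarizable pure integral variation has locally constant Hodge filtration if and only if its monodromy is finite \cite{Sc}. After a finite \'etale cover, its period map is a dominant algebraic morphism followed by a closed analytic embedding \cite[Theorem 1.1]{BBT}.
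\end{enumerate}

\subsection{The developing map}
Let $K\subset\bC$ be algebraically closed. Let $Z$ be a smooth irreducible locally closed subvariety of $\bA^m\times P$ defined over $K$, and write $(s,M):Z\to P$ for the projection. Put
\[
\theta=dM\,M^{-1}-M(s^*A)M^{-1}.
\]
This is a matrix of algebraic $1$-forms over $K$. We call $Z$ a \emph{framed variety} if $\theta$, viewed as a linear map on tangent spaces, has constant rank. This can always be arranged by shrinking $Z$.

On the universal cover $\tilde Z$ choose a flat rational basis, and define the \emph{developing map}
\[
\delta=M\Pi^{-1}:\tilde Z\to\GL(\bC).
\]
Then $d\delta\,\delta^{-1}=\theta$, and deck transformations multiply $\delta$ on the right by monodromy matrices. So $\ker\theta$ is a foliation whose leaves are locally the fibers of $\delta$. A point of $Z$ maps to a period point exactly when $\delta$ takes a value in $\GL(\Qb)$ there. We then call it a period point of $Z$. We write $G_Z\subset\GL$ for the Zariski closure of the monodromy of $s^*V$. It is defined over $\bQ$.

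A \emph{first integral} is a rational function whose differential lies in the span of the entries of $\theta$. We call $Z$ \emph{minimal} if every first integral in $K(Z)$ is constant.

\begin{lemma}\label{lem:wronskian}
Let $Z$ be minimal.
\begin{enumerate}
\item Let $R$ be a finite-dimensional $K$-space of sections of a vector bundle on $Z$. There is a dense open $Z^\circ\subset Z$, defined over $K$, such that no nonzero element of $R\otimes_K\bC$ vanishes on the germ of a leaf at a point of $Z^\circ$.
\item A rational map on $Z$, defined over $\bC$ and constant along the leaves, is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) After trivializing the bundle on an open set and taking coordinates, we may assume that $R$ consists of functions. Choose commuting rational vector fields spanning $\ker\theta$. Their field of constants in $K(Z)$ is $K$. By the Wronskian criterion \cite[II.1]{Ko}, some generalized Wronskian of a basis of $R$ is nonzero. Take for $Z^\circ$ the set where the vector fields are regular and this Wronskian does not vanish.

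(2) It suffices to treat a function $p/q$, with $p,q\in R\otimes\bC$ for some $R$. For a suitable $c\in\bC$, the function $p-cq$ vanishes on a leaf germ in $Z^\circ$. By (1) it is zero.
\end{proof}

The next statement is a form of the Ax--Schanuel theorem of \cite{BCFN,BT}. We include the short proof. Its first paragraph follows \cite[\S2]{BPT} and its second follows \cite{BCFN}.

\begin{proposition}\label{prop:AS}
If $Z$ is minimal, then $G_Z$ is connected and $\delta$ is a submersion from $\tilde Z$ to a single coset $\delta_0G_Z(\bC)$. In particular, if the leaves have dimension $d$, then
\[
\dim Z=d+\dim G_Z .
\]
\end{proposition}
\begin{proof}
Write $G=G_Z$ and let $\delta_0$ be a value of $\delta$. Choose a line $L$ in a representation of $\GL$ with stabilizer $G$. Then $\Pi^{-1}L$ is a flat subbundle of a connection on $Z$ with regular singularities, so it is algebraic \cite{De1}. The map $z\mapsto\delta(z)L=M\Pi^{-1}L$ is therefore algebraic. It is constant along leaves, hence constant. So $\delta$ takes values in $\delta_0G$.

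By the constant rank theorem, the subspace $\theta(T_zZ)$ of the Lie algebra of $\GL$ is constant along leaves. It is therefore a fixed subspace $\fh$. The identity $d\theta=\theta\wedge\theta$ shows that $\fh$ is a Lie subalgebra. Let $H$ be the corresponding connected analytic subgroup. Then $\delta(\tilde Z)\subset H\delta_0$, so $H$ contains the $\delta_0$-conjugate of the monodromy group. Thus $H$ is Zariski dense in $G'=\delta_0G\delta_0^{-1}$. It follows that $G'$ is connected and that $\fh$ contains the derived algebra of $\operatorname{Lie}G'$ \cite[7.9]{Bo}. By \ref{H1} the abelianization of $G'$ is a vector group, in which every connected complex analytic subgroup is algebraic. Hence $H=G'$.
\end{proof}

\section{The period closure}\label{sec:closure}

\subsection{Definition and countability}
We adapt to periods the closure operators of Wilkie \cite{Wi} and Kirby \cite{Ki2}. Let $\Omega=\Omega_{\bC/\Qb}$ be the space of K\"ahler differentials. A period point is a morphism $p:\Spec\bC\to P$, so the entries of $p^*\theta$ lie in $\Omega$. Let $\Theta\subset\Omega$ be the $\bC$-span of these entries, for all period points of all systems.

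\begin{defn}
The \emph{period closure} of $B\subset\bC$ is
\[
\cl(B)=\Big\{a\in\bC:\ da\in\Theta+\sum_{b\in B}\bC\,db\Big\}.
\]
We put $k=\cl(\emptyset)$.
\end{defn}

Since $\cl$ is pulled back from linear span in $\Omega/\Theta$, it is a pregeometry. Its closed sets are algebraically closed fields. When applied to complex numbers, the words \emph{independent} and \emph{basis} will refer to $\cl$. We write $\rk(x)$ for the size of a basis of a tuple $x$. If $s\in S(\Qb)$ and $p=(s,M)$ is a period point, then $p^*\theta=dM\,M^{-1}$, so the entries of $M$ lie in $k$.

A \emph{marked tuple} is a point $x\in(\bA^m\times P)(\bC)$ whose component in $P$ is a period point. A marked tuple $y$ \emph{extends} $x$ if $x$ is the image of $y$ under a coordinate projection that takes the period blocks of $x$ from among those of $y$. We call such projections \emph{admissible}. The \emph{locus} of $x$ over $K$ is its $K$-Zariski closure, shrunk so as to be a framed variety. We identify loci that have the same closure. When no field is named, loci are taken over $k$.

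We will often use that $\Omega_{F/K}\otimes_F\bC\to\Omega_{\bC/K}$ is injective for subfields $K\subset F\subset\bC$.

\begin{lemma}\label{lem:slide}
Let $K$ be algebraically closed, and let $x$ be a marked tuple with coordinates in $\cl(K)$. Then $x$ has an extension $y$ such that the entries of $y^*\theta$ span $\Omega_{K(y)/K}$. In particular the coordinates of $y$ lie in $\cl(K)$.
\end{lemma}
\begin{proof}
Append finitely many period points to $x$, obtaining $x_1$, so that the differentials of the coordinates of $x$ lie in the span of the entries of $x_1^*\theta$ in $\Omega_{K(x_1)/K}$. Let $Z$ be the locus of $x_1$ over $K$. The coordinates of $x$ are first integrals on $Z$. So every point of the leaf through $x_1$ is a marked tuple extending $x$.

Choose regular functions $u_1,\dots,u_e$ over $K$ that are local coordinates on this leaf at $x_1$. Let $y$ be a nearby point of the leaf with all $u_i(y)\in\Qb$. The cotangent space of $Z$ at $y$ is spanned by the $du_i$ and the entries of $\theta$. It surjects onto $\Omega_{K(y)/K}$, and the $du_i$ map to zero.
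\end{proof}

\begin{corollary}\label{cor:countable}
The closure of a countable set is countable. In particular $k$ is countable.
\end{corollary}
\begin{proof}
Let $K$ be countable and algebraically closed. By Lemma \ref{lem:slide}, every element of $\cl(K)$ is a coordinate of a period point on a framed variety over $K$ whose developing map is an immersion. There are countably many such varieties, and each has countably many period points.
\end{proof}

\subsection{Strong tuples}
\begin{lemma}\label{lem:minimal}
The locus of any marked tuple over $k$ is minimal.
\end{lemma}
\begin{proof}
If $f$ is a first integral over $k$ on the locus of $x$, then $f(x)\in\cl(k)=k$. Since $x$ is generic over $k$, the function $f$ is constant.
\end{proof}

Let $\ell(x)$ be the dimension of the leaves of the locus of $x$. There is a natural map
\begin{equation}\label{eq:strong}
\big(\Omega_{k(x)/k}/\langle x^*\theta\rangle\big)\otimes_{k(x)}\bC\longrightarrow\Omega/\Theta .
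\end{equation}
Its source has dimension $\ell(x)$ and its image has dimension $\rk(x)$. Hence $\rk(x)\le\ell(x)$.

\begin{defn}
A marked tuple $x$ is \emph{strong} if $\rk(x)=\ell(x)$, that is, if \eqref{eq:strong} is injective. We write $x\equiv x'$ if $x$ and $x'$ are strong tuples for the same system and have the same locus.
\end{defn}

For a strong tuple, the locus determines which sets of coordinates are independent.

\begin{lemma}\label{lem:strong}
Let $K$ be closed, let $x$ be a marked tuple, and let $t$ be a basis of $x$ over $K$ chosen among its coordinates. Then $x$ has an extension $y$ in $\cl(K,t)$ such that $dt$ and the entries of $y^*\theta$ span $\Omega_{K(y)/K}$. In particular, every marked tuple has a strong extension with the same closure.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:slide} to the algebraic closure of $K(t)$. When $K=k$ this gives $\ell(y)\le|t|=\rk(y)$.
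\end{proof}

\begin{corollary}\label{cor:ae}
If $S$ is a variety of dimension $d$ over $k$, then $\rk(s)=d$ for almost every $s\in S(\bC)$.
\end{corollary}
\begin{proof}
A point of smaller rank is a projection of a strong tuple $y$ with $\ell(y)<d$. There are countably many loci, and the period points of each form countably many leaves. So these points lie in countably many holomorphic images of manifolds of dimension less than $d$.
\end{proof}

\section{Generic solutions of period equations}

We begin with a way of choosing algebraic points that behave like generic ones.

\begin{lemma}\label{lem:degree}
Let $N$ be a connected linear algebraic group over a number field $L\subset\bC$, and let $R\subset L[N]$ be a finite-dimensional $L$-subspace. The points of $N(\Qb)$ at which no nonzero element of $R$ vanishes are dense in $N(\bC)$ for the euclidean topology.
\end{lemma}
\begin{proof}
Choose a finite surjection $u:N\to\bA^e$ over $L$. The norm of a nonzero $f\in R$ is a nonzero polynomial over $L$, is divisible by $f$, and has degree at most a constant $D$ depending only on $R$ and $u$. No such polynomial vanishes at a point $(u_1,\dots,u_e)\in\Qb^e$ for which each $u_i$ has degree greater than $D$ over $L(u_1,\dots,u_{i-1})$. These points are dense in $\bC^e$. Their preimages are dense in $N(\bC)$ because $u$ is generically \'etale.
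\end{proof}

\begin{theorem}\label{thm:generic}
Let $x$ be a strong tuple with locus $Z$. Let $Z_1$ be a minimal framed variety over $k$ that contains a period point. Let $\pi:Z_1\to Z$ be a dominant admissible projection that generically induces an isomorphism on the tangent spaces of the leaves. Then the strong tuples with locus $Z_1$ are dense in $\pi^{-1}(x)$ for the euclidean topology.
\end{theorem}

\begin{proof}
Put $d=\rk(x)$, $G=G_Z$ and $G_1=G_{Z_1}$. We write $M,\Pi,\theta,\delta$ for the objects attached to $Z_1$. Both groups are connected, by Lemma \ref{lem:minimal} and Proposition \ref{prop:AS}. Since $Z_1$ contains a period point, $\delta$ takes values in a coset $\lambda_1G_1$ with $\lambda_1\in\GL(\Qb)$.

A dominant morphism of smooth varieties has image of finite index on fundamental groups. So the projection onto the blocks of $x$ induces a surjection $G_1\to G$. Let $N$ be the identity component of its kernel.

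As $x$ is generic over $k$, the fiber $\pi^{-1}(x)$ is nonempty, and every dense open subset of $Z_1$ defined over $k$ meets it in a dense set. We may therefore assume that $\pi$ is smooth and induces an isomorphism on the tangent spaces of the leaves everywhere.

\medskip\noindent\emph{Step 1: an open subset of $Z_1$.}
Let $r$ be the rank of the system of $Z_1$, and consider the representation $T=\bigoplus_e\bigwedge^e\End(\bC^r)$ of $\GL$. The corresponding tensor construction on de Rham cohomology puts a Hodge filtration $F$ and a weight filtration $W$ on $T\otimes\cO_{Z_1}$. For each integer $q$ put
\[
\cF_q=F^q\cap W_{2q},\qquad U_q=\{u\in T:\ M^{-1}u\text{ is a section of }\cF_q\}.
\]
The $\cF_q$ are subbundles defined over $k$, and only finitely many are nonzero.

Let $\fa_1,\dots,\fa_b$ be the finitely many $\bQ$-ideals of $\fg_1=\operatorname{Lie}G_1$ with nonabelian $\bQ$-simple quotient. By \ref{H1} they are normalized by the generic Mumford--Tate group, which is connected. Each $\fg_1/\fa_i$ is a summand of the monodromy Lie algebra of $\gr^WV$. It therefore underlies a polarizable pure integral variation with infinite monodromy. Its Hodge bundles and connection are defined over $k$, because
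\[
\Pi^{-1}\fa\,\Pi=M^{-1}(\lambda_1\fa\lambda_1^{-1})M\qquad\text{for every ideal }\fa\subset\fg_1 .
\]

Finally let $Z_1\to\Alb(Z_1)$ be the generalized Albanese map \cite{Ii}. Its target is a semiabelian variety generated by the image. The map is defined over $k$ and induces an isomorphism on $H^1(-,\bQ)$.

We claim that there is a dense open $Z_1^\circ\subset Z_1$ over $k$ at every point $y$ of which the following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{c1} If $u\in T$ and $M^{-1}u$ lies in $\cF_q$ along the leaf germ at $y$, then $u\in U_q$.
\item\label{c2} If an invariant $1$-form on $\Alb(Z_1)$ pulls back to zero on the leaf germ at $y$, then it pulls back to zero on every leaf.
\item\label{c3} For each $i$, the derivative of the period map of $\fg_1/\fa_i$ is nonzero on the tangent space of the leaf at $y$.
\end{enumerate}
Conditions \ref{c1} and \ref{c2} follow from Lemma \ref{lem:wronskian}, applied to the bundles $(T\otimes\cO)/\cF_q$ and $(\ker\theta)^\vee$. Condition \ref{c3} is open and defined over $k$. Suppose it failed everywhere for some $i$. Then the period map of $\fg_1/\fa_i$ would be constant along leaves. By \ref{H2} there would be a nonconstant first integral on a finite cover of $Z_1$. The coefficients of its minimal polynomial would include a nonconstant first integral on $Z_1$, contrary to Lemma \ref{lem:wronskian}. This proves the claim.

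\medskip\noindent\emph{Step 2: the choice of a solution.}
By Proposition \ref{prop:AS},
\[
\dim\pi^{-1}(x)=(d+\dim G_1)-(d+\dim G)=\dim N .
\]
The tangent spaces of the fiber meet $\ker\theta$ trivially, so $\delta$ is an immersion on the fiber. On a small open subset of the fiber, a branch of $\delta$ takes values in the subset of $\lambda_1G_1$ where the blocks belonging to $x$ have a fixed value. That value is algebraic, since $x$ is a period point. So $\delta$ maps any small enough open set $O\subset\pi^{-1}(x)\cap Z_1^\circ$ biholomorphically onto an open subset of a coset $\lambda N$, with $\lambda\in\lambda_1G_1(\Qb)$. It suffices to find a strong tuple with locus $Z_1$ in $O$.

Choose a number field $L$ over which $\lambda$ and all the spaces $U_q\cap T_{\Qb}$ are defined. Let $R\subset L[N]$ be the span of the matrix coefficients of $T$. By Lemma \ref{lem:degree} there is $y\in O$ with $\delta(y)=\lambda\nu$, where $\nu\in N(\Qb)$ is not a zero of any nonzero element of $R$. The point $y$ is a marked tuple extending $x$, and
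\begin{equation}\label{eq:spread}
v\in T_\bQ\ \text{ and }\ \lambda\nu v\in U_q\quad\Longrightarrow\quad\lambda Nv\subset U_q .
\end{equation}
Indeed, if $\varphi$ is a linear form over $L$ vanishing on $U_q\cap T_{\Qb}$, then $g\mapsto\varphi(\lambda gv)$ belongs to $R$ and vanishes at $\nu$. It is therefore zero on $N$.

Let $Z_2\subset Z_1$ be the locus of $y$. It is minimal by Lemma \ref{lem:minimal}, so its monodromy group $G_2\subset G_1$ is connected. Since $\ell(y)\ge\rk(y)\ge d$, the leaves of $Z_2$ have dimension $d$. In particular $Z_2$ contains the leaf germ of $Z_1$ at $y$, and
\[
\dim Z_2=d+\dim G_2 .
\]
If $G_2=G_1$, then $Z_2$ is dense in $Z_1$ and $y$ is the required tuple. The remaining steps prove this equality. Since $Z_2$ dominates $Z$, the group $G_2$ surjects onto $G$, and so
\begin{equation}\label{eq:product}
G_1=NG_2 .
\end{equation}

\medskip\noindent\emph{Step 3: $G_2$ is normal in $G_1$.}
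Let $v\in T_\bQ$ span the top exterior power of $\operatorname{Lie}G_2$. By \ref{H1}, the line $\bQ v$ is a mixed Hodge substructure at a very general point of $Z_2$. It has rank one, hence type $(q,q)$ for some $q$. By continuity $\Pi^{-1}v$ lies in $\cF_q$ along all of $Z_2$, and in particular along the leaf germ at $y$. On that germ $\Pi^{-1}=M^{-1}\lambda\nu$. So \ref{c1} gives $\lambda\nu v\in U_q$, and \eqref{eq:spread} gives $\lambda Nv\subset U_q$.

Let $T'\subset T$ be the span of $G_1v$. It is defined over $\bQ$ and stable under $G_1$. The group $G_2$ preserves the line through $v$, so \eqref{eq:product} shows that $\lambda T'\subset U_q$. As $\delta$ takes values in $\lambda G_1$, at every point of $\tilde Z_1$ we have
\[
\Pi^{-1}T'=M^{-1}\delta\,T'=M^{-1}\lambda T'\subset\cF_q .
\]
Thus $T'_\bQ$ is a local system on $Z_1$ consisting of rational classes in $F^q\cap W_{2q}$. Such classes inject into $\gr^W_{2q}$, where they have type $(q,q)$, so a polarization is definite on them. The monodromy on $T'$ preserves this definite form and a lattice, and is therefore finite. Since $G_1$ is connected, it acts trivially on $T'$. In particular it fixes $v$, and so it normalizes $G_2$.

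\medskip\noindent\emph{Step 4: $G_2=G_1$.}
Suppose not. By \ref{H1}, the group $G_1/G_2$ either has a nontrivial semisimple quotient or is unipotent.

In the first case $\operatorname{Lie}G_2\subset\fa_i$ for some $i$. Then $\fg_1/\fa_i$ has trivial monodromy on $Z_2$, so its Hodge filtration is constant there by \ref{H2}. This contradicts \ref{c3}.

In the second case there is a nontrivial $\bQ$-homomorphism $G_1\to\mathbb{G}_a$ that kills $G_2$. Composing it with the monodromy gives a nonzero class in $H^1(Z_1,\bQ)$ that vanishes on $Z_2$. Hence $\Alb(Z_2)\to\Alb(Z_1)$ has a nonzero cokernel $B$. The map $Z_1\to B$ is constant on $Z_2$, and so on the leaf germ at $y$. By \ref{c2} it is constant on every leaf, and by Lemma \ref{lem:wronskian} it is constant. This is impossible, since its image generates $B$.
\end{proof}

\section{Construction of automorphisms}

\subsection{Homogeneity}
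\begin{lemma}\label{lem:forth}
Suppose $x\equiv x'$, and let $x_1$ be a strong extension of $x$. Then $x'$ has a corresponding extension $x_1'$ with $x_1'\equiv x_1$.
\end{lemma}
\begin{proof}
Choose among the coordinates of $x_1$ a basis $u$ over $x$. By Corollary \ref{cor:countable} there is a tuple $u'$ of the same length that is independent over $x'$. Independent numbers are algebraically independent, so $(x,u)\equiv(x',u')$. Replacing $x$ by $(x,u)$, we may assume that $\cl(x_1)=\cl(x)$.

The maps \eqref{eq:strong} for $x$ and $x_1$ are then injective with the same image. So the projection between the loci generically induces an isomorphism on the tangent spaces of the leaves. The locus of $x_1$ is minimal and contains the period point $x_1$. Now apply Theorem \ref{thm:generic} to $x'$.
\end{proof}

We make $\bC$ a structure $\mathcal M$ in a countable relational language, as follows. For each $\equiv$-class $C$ and each finite list $I$ of coordinate positions, introduce a predicate for the projection of $C$ to the positions $I$. By the \emph{type} of a tuple we mean its quantifier-free type in $\mathcal M$.

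\begin{lemma}\label{lem:types}
Two finite tuples $a,a'$ have the same type if and only if they occupy the same positions in strong tuples $x\equiv x'$. In that case $a\mapsto a'$ induces a $k$-isomorphism $k(a)\to k(a')$, and it preserves independence and period points among subtuples.
\end{lemma}
\begin{proof}
Every tuple occurs in a strong tuple by Lemma \ref{lem:strong}. This gives the ``only if'' part.

Conversely, let $a,a'$ occur in $x\equiv x'$, and suppose that a subtuple of $a$ occurs in some strong tuple $y$. Choose a strong extension $x_1$ of the concatenation $(x,y)$, and take $x_1'$ from Lemma \ref{lem:forth}. Let $y'$ be the part of $x_1'$ corresponding to $y$. It has the same locus as $y$. It also has the same rank, since independence inside $x_1$ is determined by the locus. So $y'\equiv y$. Equalities between coordinates of $x_1$ persist in $x_1'$, so the corresponding subtuple of $a'$ occurs in $y'$ in the same positions. By symmetry $a$ and $a'$ satisfy the same predicates.

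The assertions about fields and independence hold for $x$ and $x'$, hence for $a$ and $a'$. For period points, apply the previous paragraph with $y$ a strong extension of the given period point.
\end{proof}

\begin{proposition}\label{prop:axioms}
The structure $\mathcal M$ and the pregeometry $\cl$ have the following properties.
\begin{enumerate}[label=\textup{(Q\arabic*)}]
\item Whether $a\in\cl(b)$ depends only on the type of $(a,b)$.
\item $\mathcal M$ has infinite dimension.
\item The closure of a finite set is countable.
\item If $K,K'$ are countable closed sets, enumerated so as to have the same type, and $a\notin K$, $a'\notin K'$, then $(K,a)$ and $(K',a')$ have the same type.
\item Let $K,K'$ be as in \textup{(Q4)}, or both empty. Let $b,b'$ be finite tuples such that $(K,b)$ and $(K',b')$ have the same type, and let $a\in\cl(K,b)$. Then there is $a'$ such that $(K,b,a)$ and $(K',b',a')$ have the same type.
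\end{enumerate}
\end{proposition}
\begin{proof}
(Q1) is part of Lemma \ref{lem:types}, and (Q2) and (Q3) follow from Corollary \ref{cor:countable}.

In (Q4) and (Q5), let $f:K\to K'$ be the bijection given by the enumerations. When $K$ is closed, $f$ is a field isomorphism. By Lemma \ref{lem:strong}, every finite subset of $K$ then lies in a strong tuple $h$ with coordinates in $K$, and we have $h\equiv f(h)$. In (Q4) it follows that $(h,a)\equiv(f(h),a')$ for all such $h$, which proves the assertion.

When $K$ is empty, (Q5) follows from Lemmas \ref{lem:forth} and \ref{lem:types}, and holds with $a$ replaced by any finite tuple.

Now let $K$ be closed, and let $t$ be a basis of $b$ over $K$ chosen among its coordinates. By Lemma \ref{lem:strong} there is a marked tuple $y$ containing $b$ and $a$ such that $dt$ and the entries of $y^*\theta$ span $\Omega_{K(y)/K}$. Choose a strong tuple $h$ in $K$ such that the locus of $y$ over $K$ is defined over $k(h)$. Then $k(h,y)$ and $K$ are linearly disjoint over $k(h)$. So $dt$ is a basis of $\Omega_{k(h,y)/k(h)}$ modulo the entries of $y^*\theta$, and $(h,y)$ is strong. By the case already treated, there is $y'$ containing $b'$ with
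\[
(h,y)\equiv(h',y'),\qquad h'=f(h).
\]

We claim that $k(h',y')$ and $K'$ are linearly disjoint over $k(h')$. Let $D_i$ be the derivations of $k(h,y)$ over $k(h)$ that annihilate $y^*\theta$ and are dual to the $dt_i$. Their common constants lie in $\cl(h)\subset K$, and so equal $k(h)$. Hence the corresponding derivations $D_i'$ of $k(h',y')$ have constant field $k(h')$.

By (Q1), the subtuple $t'$ of $b'$ is independent over $K'$. So there are derivations of $\bC$ that annihilate $\Theta$ and $K'$ and are dual to the $dt'_i$. These extend the $D_i'$. By the Wronskian criterion, elements of $k(h',y')$ that are linearly independent over $k(h')$ remain so over $K'$. This proves the claim.

It follows that $f$ extends to a field isomorphism $K(y)\to K'(y')$ sending $y$ to $y'$. Let $h_1$ be any strong extension of $h$ in $K$. The tuples $(h_1,y)$ and $(f(h_1),y')$ have the same locus, whose leaves have dimension at most $\rk(h_1)+|t|$. Both tuples have at least this rank, so both are strong. Hence $(K,y)$ and $(K',y')$ have the same type, and we take for $a'$ the coordinate of $y'$ corresponding to $a$.
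\end{proof}

\subsection{Proof of the main theorems}
Properties (Q1)--(Q5) say that $\mathcal M$ is a \emph{quasiminimal pregeometry structure}. Bays--Hart--Hyttinen--Kes\"al\"a--Kirby \cite{BHHKK} proved that such structures are excellent. Together with \cite[Theorem 3.3]{Ki1}, this gives the following.

\begin{theorem}[\cite{BHHKK,Ki1}]\label{thm:excellence}
Let a structure in a countable language, with a pregeometry, satisfy \textup{(Q1)--(Q5)}. Let $f:K\to K'$ be an isomorphism between countable closed subsets, and let $g$ be a bijection from a basis of the structure over $K$ to a basis over $K'$. Then $f\cup g$ extends to an automorphism.
\end{theorem}

Recall that $\Sigma$ is the group of automorphisms of $\bC$ that fix $k$ pointwise and commute with integration. By Lemma \ref{lem:types} and \S\ref{sec:families}, every automorphism of $\mathcal M$ belongs to $\Sigma$.

\begin{theorem}\label{thm:orbits}
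Two strong tuples for the same system lie in the same $\Sigma$-orbit if and only if they have the same locus over $k$.
\end{theorem}
\begin{proof}
The condition is clearly necessary. Suppose $x\equiv x'$. By (Q1), (Q3) and (Q5), a back-and-forth argument extends $x\mapsto x'$ to an isomorphism $\cl(x)\to\cl(x')$. Any basis of $\bC$ over a countable set has cardinality $2^{\aleph_0}$, by (Q3). So Theorem \ref{thm:excellence} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
a) By Theorem \ref{thm:excellence}, every permutation of a basis of $\bC$ is induced by an element of $\Sigma$. This gives the cardinality. Let $K$ be the closure of a countable set, and let $a,a'\notin K$. Extend each of $a$ and $a'$ to a basis over $K$. Theorem \ref{thm:excellence} gives an element of $\Sigma$ that fixes $K$ and sends $a$ to $a'$. So $\bC\setminus K$ is a single orbit of the pointwise stabilizer of $K$.

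b) The independent $d$-tuples are exactly the strong tuples with locus $\bA^d$. They form one orbit by Theorem \ref{thm:orbits}, and have full measure by Corollary \ref{cor:ae}. Let $t$ be one of them, and let $a\notin k(t)$. We must move $a$ while fixing $t$. If $a\notin\cl(t)$, use the proof of a). Otherwise let $x_1$ be a strong extension of $(t,a)$ in $\cl(t)$, with locus $Z_1$. Since $a\notin k(t)$, the corresponding coordinate is not constant on the fiber of $Z_1$ over $t$. By Theorem \ref{thm:generic}, this fiber contains some $x_1'\equiv x_1$ at which that coordinate differs from $a$. Now apply Theorem \ref{thm:orbits}.

c) After shrinking $S$ we may assume that the family is good. A change of de Rham basis over $\Qb(s)$ does not affect the assertion. By Corollary \ref{cor:ae} we may assume that $\rk(s)=\dim S$. The differentials of the coordinates of $x=(s,\Pi)$ are spanned by $ds$ and the entries of $x^*\theta$, so $x$ is strong. Its locus $Z$ dominates $S$, so $G_Z$ is the identity component of $G$.

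Let $Q\subset P$ be the set of all points $(s',g\Pi(s'))$, where $g\in G(\bC)$ and $\Pi(s')$ is an analytic continuation of $\Pi$. It is closed and algebraic, as in the first paragraph of the proof of Proposition \ref{prop:AS}. It is smooth, and it is connected because the monodromy meets every component of $G$. By Proposition \ref{prop:AS} we have $Z\subset Q$ and $\dim Z=\dim S+\dim G=\dim Q$. So $Q$ is the closure of $Z$.

Hence a period point $(s,g\Pi)$ has the same locus as $x$ if and only if $g\in G(\Qb)$. Every such point is strong, and Theorem \ref{thm:orbits} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qm}]
The group $\Sigma$ acts by automorphisms of $\bC_{\mathrm{per},\Qb}$. A definable subset of $\bC$ is invariant under the pointwise stabilizer of its parameters. By Theorem \ref{thm:main}a), it either contains or misses a set with countable complement.
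\end{proof}

\section{Examples}

\subsection{Elliptic curves}
Take the Legendre family, with a de Rham basis whose first member $\alpha_1$ is holomorphic. For a $2\times2$ matrix $M$ put $\tau(M)=M_{21}/M_{11}$.

\subsubsection{Necessity of non-real coefficients}
\begin{proposition}\label{prop:real}
If $E\subset\bR$, then $\bR$ is definable without parameters in $\bC_{\mathrm{per},E}$. Moreover, if $\sigma$ satisfies Definition \ref{def:commute} with $E$ in place of $\Qb$, then $\sigma$ is the identity or complex conjugation.
\end{proposition}
\begin{proof}
The periods of $\alpha_1$ over a basis of real homology are linearly independent over $\bR$. Conversely, every non-real number is the period ratio of some elliptic curve in some integral basis. So the values of $\tau(M)$, as $M$ runs over the period matrices with coefficients in $E$, form exactly the set $\bC\setminus\bR$.

An automorphism $\sigma$ as in the statement maps this set into itself. So $\sigma^{-1}$ restricts to a field endomorphism of $\bR$, which must be the identity.
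\end{proof}

\subsubsection{Unwanted solutions}\label{sec:hecke}
Here $G=\SL_2$. Let $Q$ be as in the proof of Theorem \ref{thm:main}c), let $x=(s,\Pi)$ with $s\notin k$, and consider
\[
Z_1=\big\{\big((s_0,M_0),(s_1,M_1)\big)\in Q\times Q:\ \tau(M_0)=\tau(M_1)\big\}.
\]
On the fiber over $x$, the second block of the developing map is a local isomorphism to $\SL_2(\bC)$ whose image contains $\SL_2(\bR)$. Wherever this block lies in $\SL_2(\bQ)$, the two elliptic curves are isogenous, so $s_1$ is algebraic over $\bQ(s)$. These non-generic period points are Zariski dense in the fiber. Thus no Zariski open condition can ensure genericity, and some arithmetic choice such as Step 2 of Theorem \ref{thm:generic} is needed.

\subsection{Logarithms}\label{sec:log}
Applying Definition \ref{def:commute} to the pairs $(\mathbb{G}_m,\{1,a\})$, we find that every $\sigma\in\Sigma$ satisfies
\[
\sigma(\log a)-\log\sigma(a)\in2\pi i\,\Qb\qquad\text{for all }a\in\bC^* .
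\]
For this one family, Theorem \ref{thm:qm} is a variant of Kirby's theorem on blurred exponentiation \cite{Ki3}. Zilber's conjecture concerns the finer relation in which $2\pi i\,\Qb$ is replaced by $2\pi i\,\mathbb{Z}$. The permitted values of the developing map are then discrete, and Step 2 of Theorem \ref{thm:generic} is not available.

\end{document}
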